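\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.2cm,a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{\textbf{Definition}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\s{\mathbb S}
\newcommand\A{\mathcal A}
\newcommand\Y{\mathcal Y}
\newcommand\Z{\mathcal Z}
\newcommand\G{\mathcal G}
\newcommand\N{\mathcal N}
\newcommand\m{\mathfrak m}
\newcommand\ve{\varepsilon}
\newcommand\ol{\overline}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\im{\operatorname{Im}}

\title[Non-uniqueness on the sphere]{Non-uniqueness for the cubic Schr\"odinger equation on the sphere}
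\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35A02, 35R01, 33C55}
\keywords{Nonlinear Schr\"odinger equation, bilinear estimates, Gaussian beams, ill-posedness}

\begin{document}

\begin{abstract}
We study the cubic Schr\"odinger equation on the two-sphere below the regularity $H^{1/4}$. For every $s<1/4$ we construct arbitrarily small data in $H^s$ with two different solutions, each of which is a limit of smooth solutions in $C([0,1];H^s)$. In particular, the flow has no continuous extension to $H^s$. The exponent $1/4$ cannot be increased. The proof couples infinitely many Gaussian beams through their two-scale bilinear interaction.
\end{abstract}
\maketitle

\section{Introduction}
Let $\s^2\subset\R^3$ be the unit sphere with its invariant probability measure, and let $\Delta$ be its Laplacian. We consider the Cauchy problem
\begin{equation}\label{eq:NLS}
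i\partial_tu+\Delta u=\mu|u|^2u,\qquad u(0)=f,\qquad\mu=\pm1.
\end{equation}
Smooth data with small $L^2$ norm have global smooth solutions \cite{BGT2}. Scaling suggests a Cauchy theory in $H^s$ for all $s>0$, and on the flat torus this was established by Bourgain \cite{Bo}. On the sphere the concentration of eigenfunctions changes the picture. In 2005 Burq, G\'erard, and Tzvetkov \cite{BGT3} proved that spherical harmonics $f$ and $g$ of degrees $k\ge l\ge1$ satisfy
\begin{equation}\label{eq:BGT}
\|fg\|_{L^2}\les l^{\frac14}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
Two Gaussian beams on the same great circle saturate this bound. Together with their earlier work \cite{BGT1}, it led to the following result.

\begin{thm}[Uniform well-posedness \cite{BGT1,BGT3}]\label{thm:BGT}
If $s>1/4$, then on every bounded subset of $H^s$ the flow of \eqref{eq:NLS} extends to a Lipschitz map into $C([0,T];H^s)$ for some $T>0$. If $0\le s<1/4$ and $\mu=1$, then the flow is not uniformly continuous on bounded subsets of $H^s$.
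\end{thm}

The second statement is often called ill-posedness. It is proved with two beams of nearly equal amplitude whose phases drift apart. Their frequency tends to infinity, so these examples say nothing about continuity at any given datum. Many equations, such as Burgers' equation, are well-posed in the sense of Hadamard although their flows are not uniformly continuous. To our knowledge it has remained open whether \eqref{eq:NLS} behaves in the same way for some $0<s<1/4$. In this paper we show that it does not.

\begin{thm}[Non-uniqueness]\label{thm:main}
Let $s<1/4$, $\mu=\pm1$ and $\ve>0$. There exist $f$ with $\|f\|_{H^s}<\ve$ and two distributional solutions
$$u,\tilde u\in C([0,1];H^s(\s^2))\cap L^4([0,1]\times\s^2)$$
of \eqref{eq:NLS} with datum $f$, which do not coincide on any interval $[0,T]$, $T>0$. Each of them is the limit in this space of a sequence of smooth solutions.
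\end{thm}

\begin{cor}[Discontinuity of the flow]
Let $s<1/4$ and $0<T\le1$. The flow on smooth data has no continuous extension from any neighbourhood of $0$ in $H^s$ to $C([0,T];\mathcal D'(\s^2))$.
\end{cor}

By Theorem \ref{thm:BGT}, both statements are false for $s>1/4$. Our datum depends on $s$, and we make no claim at $s=1/4$. Two features of the construction are worth noting.
\begin{enumerate}[(1).]
\item There is no norm inflation. The approximating solutions stay bounded in $H^s$ and converge strongly, and both limits conserve mass.
\item Uniqueness is lost through the breaking of a symmetry. The datum is invariant under a quarter turn about the vertical axis, and $u$ is not. The second solution is the rotation of the first.
\end{enumerate}

Our argument has parallels with the work of Guo, Han, and Tacy \cite{GHT} on $L^p$ bilinear quasimode estimates. They regard a product of two waves as the restriction of a tensor product to the diagonal, and separate waves that propagate in the same direction from those that do not. At low $p$ their estimates are saturated by a thin beam nested in a wider one. Similar ideas appear here twice. A quantitative form of such a dichotomy shows that only nearly collinear interactions matter in \eqref{eq:NLS}. Nested beams then provide the coupling between different scales.

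Specifically, we place on the equator a beam of degree about $K^j$ and mass about $A^jK^{-j/2}$ for every large $j$, where $1\ll A\ll K$. The $j$th beam evolves on the time scale $A^{-j}$, and we choose its transverse profile to be linearly unstable. When it leaves this profile, it gives a small push to the wider beam $j-1$, which then does the same. The times $A^{-j}$ are summable, so a perturbation at infinite frequency reaches finite frequency in finite time.

\subsection*{Related literature}
The instability in Theorem \ref{thm:BGT} was refined by Banica \cite{Ba}. The recent paper \cite{QSZZ}, on ill-posedness for power nonlinearities on $\s^2$, still records the failure of uniform continuity as the known obstruction in the cubic case. For random data below $H^{1/4}$ see \cite{BCLST,BCST}, where the resonant part of the nonlinearity also plays the leading role. On the circle, Christ \cite{Ch} found non-unique generalised solutions and Molinet \cite{Mo} proved discontinuity of the flow, both in spaces larger than $L^2$.

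Several of our tools have precedents. Deng, Zhang, and Zhao \cite{DZZ} used the decomposition of tensor products to prove bilinear estimates on $\s^3$. Huang and Sogge \cite{HS} related Strichartz estimates on spheres to those on the circle by an angular decomposition. Frequency-dependent time intervals were used in \cite{IKT,KT}. A single beam is governed by the resonant system of the harmonic oscillator \cite{Fe}, and the instability of its second excited state is known in the physics literature, see \cite{ZAKP}. The picture of an error that travels from small to large scales in finite time goes back to Lorenz \cite{Lo}. Linear instability was turned into non-uniqueness for forced fluid equations in \cite{Vi,ABC}.

\subsection*{Organisation}
Section \ref{sec:loc} contains the multilinear estimates and shows that mass stays localised in frequency. In Section \ref{sec:red} we reduce the evolution of the beams to a flat model. In Section \ref{sec:proof} we analyse this model and prove Theorem \ref{thm:main}. Section \ref{sec:app} is an appendix on Gaussian beams and Hermite functions.

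We write $\la x\ra=1+|x|$, and $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm. The space of spherical harmonics of degree $k$ is $E_k$, with projection $\pi_k$ and eigenvalue $\lambda_k=k(k+1)$. We set $u_k=\pi_ku$, and $P_M=\sum_{M\le\la k\ra<2M}\pi_k$ for dyadic $M\ge1$. The number $\eta>0$ is sufficiently small, and in exponents $C\eta$ the constant $C$ is absolute. We take $\mu=1$ until \S\ref{sec:end}; the sign does not affect any estimate.

\section{Multilinear estimates and localisation}\label{sec:loc}

\subsection{Products of spherical harmonics}
\begin{lemma}\label{lem:diag}
Let $f\in E_k$ and $g\in E_l$. Then $\pi_j(fg)=0$ unless $|k-l|\le j\le k+l$, and
$$\sum_j\frac{\|\pi_j(fg)\|^2}{c_{klj}^2}\les\|f\|^2\|g\|^2,\qquad
c_{klj}^2=\frac{\la k\ra\la l\ra}{\big(\la k+l+j\ra\la k+l-j\ra\la j+k-l\ra\la j-k+l\ra\big)^{1/2}}.$$
\end{lemma}
\begin{proof}
Let $S:E_k\otimes E_l\to L^2(\s^2)$ be restriction to the diagonal. The kernel of $SS^*$ is $(2k+1)(2l+1)(\mathsf P_k\mathsf P_l)(x\cdot y)$, where $\mathsf P_k$ is the Legendre polynomial. The Ferrers--Adams formula \cite[\S6.8]{AAR} reads
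$$\mathsf P_k\mathsf P_l=\sum_j\frac{2j+1}{2n+1}\,\frac{b_{n-k}b_{n-l}b_{n-j}}{b_n}\,\mathsf P_j,\qquad 2n=k+l+j,\quad b_n=4^{-n}\binom{2n}n\approx\la n\ra^{-\frac12},$$
where $|k-l|\le j\le k+l$ and $k+l+j$ is even. Hence $SS^*=\sum_j\tilde c_j^{\,2}\pi_j$ with $\tilde c_j\approx c_{klj}$ for these $j$. The maps $\tilde c_j^{-1}S^*|_{E_j}$ are isometries with orthogonal ranges, and we apply Bessel's inequality to $f\otimes g$.
\end{proof}

For a quadruple of degrees $\mathbf k=(k_1,k_2,k_3,k_4)$ define
$$\Omega=\lambda_{k_1}-\lambda_{k_2}+\lambda_{k_3}-\lambda_{k_4},\qquad D=\min\big\{|x_1-x_2+x_3-x_4|:x_i=\pm(k_i+\tfrac12)\big\}.$$
The integer $D$ measures how far four waves of these degrees are from interacting along one line. Fix signs that attain the minimum, and put $\ell=x_1-x_2+x_3-x_4$, $p=x_1-x_4$ and $q=x_3-x_4$. Then
\begin{equation}\label{eq:Omega}
\Omega=\ell(2x_2+\ell)-2pq=p(x_1+x_4)-(p-\ell)(x_2+x_3).
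\end{equation}

\begin{prop}[Gain from transversality]\label{prop:quad}
If $k_1\ge k_2\ge k_3\ge k_4$ and $f_i\in E_{k_i}$, then
$$\Big|\int f_1f_2f_3f_4\Big|\les\la k_3\ra^{\frac14}\la k_4\ra^{\frac14}\la D\ra^{-\frac14}\prod\|f_i\|.$$
\end{prop}
\begin{proof}
The integral vanishes unless $k_1\le3k_2$. For $k\ge l$ put $d=\min(k+l-j,j-k+l)$. The two entries add up to $2l$, so
\begin{equation}\label{eq:c}
c_{klj}^2\les\Big(\frac{\la k\ra}{\la j\ra}\Big)^{\frac12}\Big(\frac{\la l\ra}{\la d\ra}\Big)^{\frac12}.
\end{equation}
Split the four functions into two pairs. If $d$ and $d'$ belong to the two pairs and to the same $j$, then $D\le d+d'+2$.

If $k_4\le k_2/2$, write the integral as $\sum_j\int\pi_j(f_1f_3)\pi_j(f_2f_4)$. Only $j\ge k_1/6$ contribute, and Lemma \ref{lem:diag}, \eqref{eq:c} and the Cauchy--Schwarz inequality give the result.

Otherwise all degrees are comparable. Integration by parts gives
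$$\Big(\sum\lambda_{k_i}\Big)\int f_1f_2f_3f_4=-\int\Delta(f_1f_2)f_3f_4-\int\Delta(f_1f_3)f_2f_4-\int\Delta(f_1f_4)f_2f_3.$$
Expand each term in $j$ as before. The extra factor $\lambda_j/\sum\lambda_{k_i}$ absorbs the first factor in \eqref{eq:c} for both pairs.
\end{proof}

In particular we recover \eqref{eq:BGT} in the form
\begin{equation}\label{eq:pot}
\big\|\pi_k|g|^2\pi_k\big\|\les\la\min(k,l)\ra^{\frac12}\|g\|^2\quad\text{for }g\in E_l.
\end{equation}

\subsection{Trilinear estimates}
Put $v=e^{-it\Delta}u$. Then \eqref{eq:NLS} becomes $i\partial_tv=\G_1(v,v,v)$, where for a bounded symbol $\m$
$$\G_\m(v^1,v^2,v^3)=\sum_{\mathbf k}\m(\mathbf k)e^{-it\Omega}\,\pi_{k_4}\big(v^1_{k_1}\ol{v^2_{k_2}}v^3_{k_3}\big).$$
Let $\alpha=1/40$. For $2\pi$-periodic functions of $t$ with values in $L^2(\s^2)$ set
$$\|v\|_\A=\sum_{\tau\in\mathbb Z}\la\tau\ra^\alpha\|\hat v(\tau)\|,\qquad\|G\|_\Y=\|\hat G\|_{\ell^{16}L^2},\qquad\|G\|_\Z=\|\la\tau\ra^{-\alpha}\hat G\|_{\ell^{16}L^2}.$$
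On an interval $I\subset[0,1]$ we take the infimum over square integrable extensions. The norm $\A$ controls the H\"older norm $C^\alpha_tL^2$, and $\|G\|_\Z\le\|G\|_\Y\les\|G\|_{L^2_tL^2}$. For $t_0\in I$ and a subinterval $I'\subset I$,
\begin{gather}
\Big\|\int_{t_0}^t1_{I'}G\Big\|_{\A(I)}\les|I'|^{\frac1{32}}\|G\|_{\Y(I')},\label{eq:short}\\
\Big\|\int_{t_0}^tG\Big\|_{\A(I)}\les\|G\|_{\Z(I)},\qquad\Big|\int_I\la G,v\ra\,dt\Big|\les\|G\|_{\Z(I)}\|v\|_{\A(I)}.\label{eq:dual}
\end{gather}
Indeed, termwise integration gives $\|\int_{t_0}^tG\|_{\A(I)}\les\sum\la\tau\ra^{\alpha-1}\|\hat G(\tau)\|$. The three bounds then follow from the inequalities of H\"older and Young, because $\alpha<1/32$, $\|\hat1_{I'}\|_{\ell^{32/31}}\les|I'|^{1/32}$ and $\|\la\tau\ra^\alpha\hat1_I\|_{\ell^{16/15}}\les1$.

\begin{prop}\label{prop:tri}
Let $\m$ be supported where $M_i\le\la k_i\ra<2M_i$, $1\le i\le4$. Put $\bar M=\max M_i$ and $\Gamma=(M_1M_2M_3M_4)^{1/4}\bar M^{-1/2+\eta}$. Then $\G=\G_\m(v^1,v^2,v^3)$ satisfies
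\begin{align}
\|\G\|_{\Y(I)}&\les\Gamma\sup|\m|\prod\|v^i\|_{\A(I)},\label{eq:triY}\\
\|\G\|_{\Z(I)}&\les\Gamma\sup\big(|\m|\la\Omega\ra^{-\alpha}\la D\ra^{-\alpha}\big)\prod\|v^i\|_{\A(I)}.\label{eq:triZ}
\end{align}
If $\m$ is supported in $|\Omega|\le W$ with $W\ge1$, then also
\begin{equation}\label{eq:tripoint}
\|\G(t)\|\les\Gamma W\sup|\m|\prod\|v^i(t)\|.
\end{equation}
\end{prop}
\begin{proof}
First let the $v^i$ be unit vectors independent of $t$, let $|\m|\le1$, and restrict to $\la D\ra\approx H$. Write $G_\Omega$ for the coefficient of $e^{-it\Omega}$ in $\G$, and $a^i_k=\|v^i_k\|$. The two largest $M_i$ may be assumed comparable. Proposition \ref{prop:quad} and duality give
$$\|\pi_{k_4}G_\Omega\|\les\Gamma\bar M^{-\eta}H^{-\frac14}\sum a^1_{k_1}a^2_{k_2}a^3_{k_3},$$
summed over the admissible triples with the given $k_4$ and $\Omega$. For every $\ve>0$, the divisor bound and Bourgain's estimate \cite{Bo} give
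$$\Big\|\sum_{|k|\le M}a_ke^{it\lambda_k}\Big\|_{L^4(\T)}+\Big\|\sum_{|k|\le M}a_ke^{it\lambda_k+iky}\Big\|_{L^6(\T^2)}\les M^\ve\|a\|_{\ell^2}.$$
The first of these bounds, with duality in $k_4$, yields $\sup_\Omega\|G_\Omega\|\les\Gamma H^{-1/4}$. This proves \eqref{eq:tripoint}.

Next, replacing $k_i$ by $-1-k_i$ does not change $\lambda_{k_i}$. Up to such replacements, the set $\la D\ra\approx H$ is covered by $O(H)$ relations $k_1-k_2+k_3-k_4=\ell$. For each of them, the $\ell^2$ norm of the triple sum in $(k_4,\Omega)$ is at most the $L^2(\T^2)$ norm of a product of three exponential sums. So the second bound yields $\|G_\Omega\|_{\ell^2L^2}\les\Gamma H^{3/4}$. By interpolation, $\|G_\Omega\|_{\ell^{16}L^2}\les\Gamma H^{-1/8}$, which is summable in dyadic $H$ even after multiplication by $H^\alpha$.

In general, expand each $v^i$ in a Fourier series in time. The output frequency is $\tau=\tau_1-\tau_2+\tau_3-\Omega$, and $\la\tau\ra^{-\alpha}\le\la\Omega\ra^{-\alpha}\prod\la\tau_i\ra^\alpha$. Minkowski's inequality gives \eqref{eq:triY} and \eqref{eq:triZ}.
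\end{proof}

\subsection{Localisation in frequency}
Define the set of nearly resonant, nearly collinear quadruples
$$\mathcal R(M,W)=\{\mathbf k:\ \max k_i\le MW,\ |\Omega|\le W,\ D\le W\}.$$
For $1\le W\le M$, \eqref{eq:Omega} gives $|pq|\les MW^2$ on this set.

\begin{prop}[A priori bounds]\label{prop:apriori}
Let $u$ be a smooth solution with $\|P_Mu(0)\|\le\ve M^{-1/4+\eta}$ for all $M$, where $\ve$ is small depending on $\eta$. Then
\begin{equation}\label{eq:apriori}
\|P_Mv\|_{\A([0,1])}\les M^{-\frac14+C\eta}.
\end{equation}
If $\chi$ is real, even, supported in $M/8\le|x|\le8M$, and $|\chi^{(n)}|\les M^{-3n/4}$ for $n\le2$, then
\begin{equation}\label{eq:mass}
\Big|\sum_k\chi(k+\tfrac12)\big(\|u_k(t)\|^2-\|u_k(0)\|^2\big)\Big|\les M^{-\frac12-\frac1{500}}\quad\text{for }0\le t\le1.
\end{equation}
\end{prop}
\begin{proof}
Suppose that $\|P_Mu(t)\|\le EM^{-1/4+\eta}$ on $[0,T]$ for all $M$, with $E$ small and $T\le1$. Put $\sigma=160\eta$ and
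$$X(\rho)=\sup\big\{M^{\frac14-\eta}\|P_Mv\|_{\A(I)}:\ M\ge1,\ I\subset[0,T],\ |I|\le\rho M^{-\sigma}\big\}.$$
Since $u$ is smooth, \eqref{eq:short} gives $X(\rho)\le2E$ for small $\rho$. Let $\rho\le1$ and $|I|\le2\rho M^{-\sigma}$. Decompose Duhamel's formula for $P_Mv$ dyadically. For the piece with largest frequency $\bar M$, split $I$ into $O((\bar M/M)^\sigma)$ intervals of length at most $\rho\bar M^{-\sigma}$. By \eqref{eq:short} and \eqref{eq:triY}, this piece contributes at most a constant times
$$(\bar M/M)^\sigma\,\bar M^{-5\eta}\,M^{\frac14}\bar M^{-\frac12+4\eta}X(\rho)^3.$$
Summing, we obtain $X(2\rho)\le E+CX(\rho)^3$, and hence $X(1)\le2E$. The same computation on $[0,T]$, with $O(\bar M^\sigma)$ intervals, gives $\|P_Mv\|_{\A([0,T])}\les EM^{-1/4+\sigma}$. Consequently, if $\m$ is supported where $\max\la k_i\ra\approx\bar M$, then
\begin{equation}\label{eq:piece}
\|P_{M_4}\G_\m(v,v,v)\|_{\Z([0,T])}\les E^3M_4^{\frac14}\bar M^{-\frac12+C\eta}\sup\big(|\m|\la\Omega\ra^{-\alpha}\la D\ra^{-\alpha}\big).
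\end{equation}

After symmetrisation, the sum in \eqref{eq:mass} equals $\frac12\im\int_0^t\la\G_\m(v,v,v),v\ra$ with
$$\m=\chi(x_2)+\chi(x_4)-\chi(x_1)-\chi(x_3).$$
This symbol vanishes unless $\bar M\ges M$. Take $W=M^{1/10}$. On $\mathcal R(M,W)$,
$$|\m|\les|pq|\sup|\chi''|+D\sup|\chi'|\les M^{-\frac3{10}}.$$
Off this set, \eqref{eq:piece} gains $W^{-\alpha}=M^{-1/400}$. By \eqref{eq:dual}, we obtain \eqref{eq:mass} on $[0,T]$ with an additional factor $E^4$ on the right. In particular $\|P_Mu(t)\|^2\les(\ve^2+E^4)M^{-1/2+2\eta}$. Taking $E$ to be a large multiple of $\ve$, we reach $T=1$ by continuity.
\end{proof}

\section{Reduction to a flat model}\label{sec:red}
Let $h_n$ be the normalised Hermite functions on $\R$, and write $g_n=\la g,h_n\ra$. Let $e_{k,n}$, $0\le n\le2k$, be the standard orthonormal basis of $E_k$, where $e_{k,n}$ has angular dependence $e^{i(k-n)\theta}$. For fixed $n$ it is a beam along the equator with transverse profile $h_n$, see \S\ref{sec:beams}. We identify $E_k$ with a subspace of $L^2(\R)$ by $e_{k,n}\mapsto h_n$.

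Let $A\ge20$, and let $K$ be an even power of $1+\sqrt2$ with $K^\eta\ge A$. Set
$$\Lambda_j=A^j,\qquad m_j=\tfrac12A^jK^{-j/2},\qquad\kappa=AK^{-1/2},$$
and choose integers $N_j\equiv2\pmod4$ with $|N_j-K^j|\le2$. Fix a unit vector $g^*$ in the span of $h_0,h_2,h_4$. For $J\ge j_0$ let $u^J$ be the solution with datum
\begin{equation}\label{eq:data}
f_J=\sum_{j_0\le j<J}m_j^{1/2}e_{N_j,2}+m_J^{1/2}\sum_ng^*_ne_{N_J,n}.
\end{equation}
We fix $j_0$ so large that Proposition \ref{prop:apriori} applies. The solution is even in the vertical coordinate, so only even $n$ occur. Constants in this section may depend on $A$ and $K$, but not on $J$.

For $q>0$ and $g\in L^2(\R)$ define the operator $T_q[g]$ by
\begin{equation}\label{eq:T}
\la T_q[g]h_{n_1},h_{n_2}\ra=\sum_{n_1+n_3=n_2+n_4}g_{n_3}\ol{g_{n_4}}\int(h_{n_1}h_{n_2})(q^{-\frac12}y)\,(h_{n_3}h_{n_4})(y)\,dy.
\end{equation}
It is self-adjoint with norm $O(\min(1,q^{1/2})\|g\|^2)$, by Lemma \ref{lem:pair}.

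\begin{defn}[Chains]
A \emph{chain} of height $I\in\{0,1,\dots,\infty\}$ is a family of even unit vectors $\psi_i(\tau)\in L^2(\R)$, indexed by the integers $i\le I$ and by $\tau\ge0$, which solves
\begin{equation}\label{eq:chain}
i\dot\psi_i=A^i\big(T_1[\psi_i]+V_i\big)\psi_i,\qquad V_i=2\sum_{d\ne0}\kappa^dT_{K^d}[\psi_{i+d}].
\end{equation}
Here $\psi_i=0$ for $i>I$, $\psi_i(0)=h_2$ for $i<I$, and $\psi_I(0)=g^*$ if $I<\infty$.
\end{defn}

With $v^J=e^{-it\Delta}u^J$, the $j$th beam in its own time is
$$\phi^J_j(\tau)=m_j^{-1/2}\pi_{N_j}v^J(\tau/\Lambda_j).$$

\begin{prop}[Convergence to a chain]\label{prop:limit}
Let $j_\nu\to\infty$ and $J_\nu\ge j_\nu$, and put $\psi_i^\nu(\tau)=\phi^{J_\nu}_{j_\nu+i}(A^i\tau)$. After passing to a subsequence, there is a chain of height $I=\lim(J_\nu-j_\nu)$ such that for every $i\le I$,
$$\psi_i^\nu\otimes\ol{\psi_i^\nu}\to\psi_i\otimes\ol{\psi_i}\quad\text{in trace norm, locally uniformly in }\tau.$$
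\end{prop}

The difficulty is that the very thin beams evolve for arbitrarily long in their own time, so that their shape is not under control. We only use that they stay in the bands
$$B_j=\{k:|k-N_j|\le N_j^{3/4}\},\qquad j\ge j_0.$$
Apply \eqref{eq:mass} to a bump function that is supported in $B_j$ and equals $1$ near $N_j$, and to dyadic pieces of one minus the sum of these bumps. For $u=u^J$ and $0\le t\le1$ we find
\begin{equation}\label{eq:bands}
\sum_{k\in B_j}\|u_k\|^2=m_j1_{j\le J}+O\big(N_j^{-\frac12-\frac1{500}}\big),\qquad\sum_{k\notin\bigcup B_j}\|P_Mu_k\|^2\les M^{-\frac12-\frac1{500}}.
\end{equation}

\subsection{The equation in one band}
Fix a large $l\le J$. Write $N=N_l$, $B=B_l$, $W=N^{1/10000}$ and $\delta=10^{-6}$. We call a term \emph{negligible} if its $\Z([0,1])$ norm is $O(N^{-1/4-\delta})$. Let $\G_B$ be the trilinear operator whose symbol is the indicator function of $B^4$, and put
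$$V=V_{\rm lo}+V_{\rm hi},\qquad V_{\rm lo}=2\Big|\sum_{k\le W}u_k\Big|^2,\qquad V_{\rm hi}=2\sum_{k>W,\,k\notin B}|u_k|^2.$$

\begin{lemma}\label{lem:band}
Up to a negligible term,
$$i\partial_t\sum_{k\in B}v_k=\G_B(v,v,v)+\sum_{k\in B}\pi_k(Vv_k).$$
\end{lemma}
\begin{proof}
Let $k_4\in B$. By \eqref{eq:piece}, any set of quadruples outside $\mathcal R(N,W)$ is negligible. Inside $\mathcal R(N,W)$ we may also discard any set of quadruples in which some degree $k_i\ges N/W$ belongs to no band. This follows from \eqref{eq:tripoint} and \eqref{eq:bands}.

Consider one of the remaining quadruples. By the symmetry between $k_1$ and $k_3$ we may assume $|p|\le|q|$, so that $|p|\les N^{1/2}W$. If $p=0$, then $k_1=k_4$ and $|\lambda_{k_2}-\lambda_{k_3}|\le W$. Hence $k_2=k_3$ or $k_2,k_3\le W$, and the quadruple occurs on the right-hand side.

Suppose $p\ne0$, and put $p'=p-\ell=x_2-x_3$. Then $|p'|\le2W|p|$, and the second identity in \eqref{eq:Omega} gives $|x_2+x_3|\ges N/W$. Since $|p'|\les N^{1/2}W$, the degrees $k_2$ and $k_3$ lie in one band $B_{l'}$, and $k_1\in B$. If $l'=l$, the quadruple occurs in $\G_B$.

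If $l'\ne l$, then $|q|\ges N$. So $|p|,|p'|\les W^2$, and also $K^{|l'-l|}\les W$. By \eqref{eq:Omega} again, for one choice of sign,
$$|p\pm p'K^{l'-l}|\les W^3N^{-\frac14}.$$
The number on the left is a nonzero element of $\mathbb Z[\sqrt2]$. Its conjugate $p\pm p'K^{l-l'}$ is $O(W^3)$, and the product of the two is a nonzero integer. This is impossible because $W^6\ll N^{1/4}$.
\end{proof}

\begin{lemma}\label{lem:side}
Fix $T$, and let $r=\sum_{k\in B,\,k\ne N}v_k$. For large $l$, on the interval $[0,T/\Lambda_l]$ we have $\|r\|\les N^{-1/4-3\delta/4}$ and
\begin{equation}\label{eq:onebeam}
i\partial_tv_N=\pi_N\big((|v_N|^2+V)v_N\big)+\mathcal E,\qquad\|\mathcal E\|_\Z\les N^{-\frac14-\frac\delta2}.
\end{equation}
\end{lemma}
\begin{proof}
The part of $\G_B(v_N,v_N,v_N)$ outside $E_N$ has $|\Omega|\ge N$, so it is negligible. By Lemma \ref{lem:band}, every other non-negligible term in the equation for $r$ contains a factor $r$. By \eqref{eq:triY} and \eqref{eq:apriori}, these terms have $\Y(I)$ norm $O(N^{C\eta}\|r\|_{\A(I)})$. Set
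$$y(t)=N^{\frac14}\sup_{[0,t]}\|r\|+N^{-\delta}.$$
On intervals $I\subset[0,t]$ of length $N^{-C'\eta}$, with $C'$ large, \eqref{eq:short} lets us absorb these terms. Together with \eqref{eq:dual} this gives $\|r\|_{\A(I)}\les N^{-1/4}y(t)$. Adding the Duhamel integrals over such intervals, we obtain
\begin{equation}\label{eq:rA}
\|r\|_{\A([0,t])}\les N^{-\frac14+C\eta}y(t).
\end{equation}

Now $r(0)=0$, and we compute $\|r(t)\|^2$ by pairing the equation with $r$. The real potential $V$ contributes nothing. The negligible terms, and the terms of $\G_B$ with at least two factors $r$, are estimated by \eqref{eq:dual}, \eqref{eq:triY} and \eqref{eq:rA}. In the terms with exactly one factor $r$, the part with $|\Omega|>N/10$ is negligible. If $|\Omega|\le N/10$, the degree of that factor and the output degree determine each other, since the eigenvalues in $B$ are $N$-separated. By Proposition \ref{prop:quad}, this part has $L^2$ norm $O(N^{1/2}\|v_N\|^2\|r\|)=O(\Lambda_l\|r\|)$ at each time. Altogether,
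$$y(t)^2\les N^{C\eta}\big(N^{-\delta}y(t)+y(t)^3\big)+\Lambda_l\int_0^ty^2.$$
For $t\le T/\Lambda_l$, Gronwall's inequality gives $y\les N^{C\eta}(N^{-\delta}+y^2)$. By continuity, $y\les N^{-3\delta/4}$. Finally, \eqref{eq:onebeam} follows from Lemma \ref{lem:band}, \eqref{eq:triY} and \eqref{eq:rA}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}}
We may assume that $J_\nu-j_\nu$ is constant or tends to infinity. Fix $i\le I$ and a bounded interval of $\tau$. We use the notation above with $l=j_\nu+i$. Let $\Pi_R$ be the projection onto the modes $n\le R$. By \eqref{eq:bands} and Lemma \ref{lem:side}, $\|\psi_i^\nu\|\to1$ uniformly.

\smallskip\noindent\textbf{Step 1: the equation modulo phases.}
Put $H^\nu=\Lambda_{j_\nu}^{-1}\pi_N(|v_N|^2+V_{\rm hi})\pi_N$. By \eqref{eq:pot} and \eqref{eq:bands}, the band $B_{l+d}$ contributes $O(A^i\min(A^d,\kappa^d))$ to its norm, and the degrees outside all bands contribute $o(1)$. For fixed $d$, the degrees in $B_{l+d}$ other than $N_{l+d}$ contribute $o(1)$ by Lemma \ref{lem:side}. If $l+d>J_\nu$, the whole band contributes $o(1)$.

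Let $L_+$ be the raising operator of \S\ref{sec:beams}. Bernstein's inequality gives $\|L_+V_{\rm lo}\|_{L^\infty}\les W^3$. By Lemma \ref{lem:comm}, on the range of $\Pi_R$ the operator $\pi_NV_{\rm lo}\pi_N$ is a real scalar up to $O(W^3N^{-1/2})$. Hence \eqref{eq:onebeam}, \eqref{eq:dual} and \eqref{eq:apriori} give, for every fixed self-adjoint $O=\Pi_RO\Pi_R$,
\begin{equation}\label{eq:weak}
\la O\psi_i^\nu,\psi_i^\nu\ra\Big|_0^\tau=2\im\int_0^\tau\la H^\nu\psi_i^\nu,O\psi_i^\nu\ra+o(1).
\end{equation}
Along a subsequence, the matrix entries of $\psi_i^\nu\otimes\ol{\psi_i^\nu}$ therefore converge locally uniformly, for every $i$.

\smallskip\noindent\textbf{Step 2: no mass escapes to $n=\infty$.}
Fix $d\ne0$, let $k=N_{l+d}$, and let $g\in E_k$ be any unit vector. We claim that for fixed $n$, uniformly in $g$,
\begin{equation}\label{eq:tight}
N^{-\frac12}\big\|(1-\Pi_R)\pi_N(|g|^2e_{N,n})\big\|\les R^{-\frac12}+N^{-\frac14}.
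\end{equation}
Put $k_*=\min(k,N)$, and split $|g|^2=\rho_1+\rho_2$ into degrees $j\le k_*$ and $j>k_*$. By Lemma \ref{lem:diag},
$$\|\pi_N\rho_2\pi_N\|\les\sup_{k_*<j\le2k_*}c_{kkj}c_{NNj}\les N^{\frac14},\qquad\|\pi_N(L_+\rho_1)\pi_N\|\les\sup_{j\le k_*}\la j\ra c_{kkj}c_{NNj}\les N.$$
So $S=N^{-1/2}\pi_N\rho_1\pi_N$ is bounded, and $\|[L_+,S]\|\les N^{1/2}$. It follows that $\|L_+Se_{N,n}\|\les N^{1/2}$. The vector $Se_{N,n}$ contains only modes $n'\le N+n$, for which $\|L_+e_{N,n'}\|^2\ges n'N$. This proves \eqref{eq:tight}.

Let $y_R^\nu=\|(1-\Pi_R)\psi_i^\nu\|^2$, and take $O=\Pi_R$ in \eqref{eq:weak}. The integrand has imaginary part $\im\la(1-\Pi_R)\psi_i^\nu,H^\nu\Pi_R\psi_i^\nu\ra$. Let $R\ge2R'$. In $H^\nu\Pi_R\psi_i^\nu$, replace every occurrence of $\psi_i^\nu$ by $\Pi_{R'}\psi_i^\nu$, at the cost of $O((y^\nu_{R'})^{1/2})$. The cubic term then contains only modes $n\le2R'$. By \eqref{eq:tight} and Step 1, the part of the potential term with $n>R$ tends to zero as $\nu\to\infty$ and then $R\to\infty$. Finally let $R'\to\infty$. The function $y=\lim_R\lim_\nu y_R^\nu$ satisfies $y(\tau)\les\int_0^\tau y$, so it vanishes. By Dini's theorem, $\psi_i^\nu\otimes\ol{\psi_i^\nu}$ converges locally uniformly in trace norm to a rank one projection $\varrho_i$.

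\smallskip\noindent\textbf{Step 3: the limit.}
We have $2m_lN_l^{1/2}/\Lambda_l\to1$ and $m_{l+d}=\kappa^dm_l$. By Step 1, Step 2 and \eqref{eq:coeff}, $H^\nu$ converges weakly to the operator $H_i=A^i(T_1[\psi_i]+V_i)$, which depends on the vectors only through the projections $\varrho_{i+d}$. So \eqref{eq:weak} becomes $i\dot\varrho_i=[H_i,\varrho_i]$. Define $\psi_i$ by applying the propagator of $H_i$ to its initial value. Then $\varrho_i=\psi_i\otimes\ol{\psi_i}$, and the $\psi_i$ form a chain.\qed

\section{Proof of non-uniqueness}\label{sec:proof}
Let $L=(y+\partial_y)/\sqrt2$ and $\N=L^*L$. For a unit vector $g\in L^2(\R)$ put
$$a(g)=(1-|g_2|^2)^{\frac12},\qquad b(g)=(|g_0|^2+|g_4|^2)^{\frac12},\qquad Q(g)=\sum_n\sqrt{(n+1)(n+2)}\,g_{n+2}\ol{g_n}.$$
We write $\Pi^\perp$ for the projection onto the orthogonal complement of $h_2$, and $\|g\|_1=\|(1+\N)^{1/2}g\|$. Note that
\begin{equation}\label{eq:moment}
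\|\Pi^\perp g\|_1^2=3a(g)^2+\|Lg\|^2-2.
\end{equation}

\subsection{Flat model: one beam}
Consider an even unit solution of $i\dot\psi=(T_1[\psi]+V)\psi$, where $V(\tau)$ is self-adjoint and $\|V\|\les1$. While $a=a(\psi)\le1/2$, write $\psi=e^{i\varphi}(\sqrt{1-a^2}\,h_2+w)$ with $w\perp h_2$. Then
\begin{equation}\label{eq:w}
i\dot w=\mathcal Lw+\Pi^\perp Vh_2+\Pi^\perp\big(V-\la Vh_2,h_2\ra\big)w+O(a^2).
\end{equation}
With $\beta_n=2\int h_2^2h_n^2-\int h_2^4$ and $c=\int h_0h_2^2h_4$, the linear part is
$$(\mathcal Lw)_4=\beta_4w_4+c\ol{w_0},\qquad(\mathcal Lw)_0=\beta_0w_0+c\ol{w_4},\qquad(\mathcal Lw)_n=\beta_nw_n\quad(n\ge6).$$
Put $\beta=(\beta_4+\beta_0)/2$ and $\omega=(\beta_4-\beta_0)/2$. The computation in \S\ref{sec:integrals} shows that $c>\beta>0$. Define
$$\gamma=\sqrt{c^2-\beta^2},\qquad\zeta=\gamma-i\omega,\qquad\xi=(-\beta+i\gamma)/c.$$
Then $|\xi|=1$ and $\xi\notin\R$. We use the coordinates
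$$z=w_4-\xi\ol{w_0},\qquad z'=w_4-\ol\xi\,\ol{w_0},\qquad w'=\sum_{n\ge6}w_nh_n.$$
The linear equation $i\dot w=\mathcal Lw$ becomes $\dot z=\zeta z$ and $\dot z'=(-\gamma-i\omega)z'$, and it conserves $\|w'\|$. The unstable direction $z'=w'=0$ is given by $\ol{w_0}=\xi w_4$.

We choose $g^*$ in \eqref{eq:data} to have $\varphi=0$, $z'=w'=0$ and $|z|=K^{-0.9}$. Since $|g^*_0|=|g^*_4|$, we have $\|Lg^*\|^2=\|Lh_2\|^2=2$.

\begin{lemma}[Choice of $A$]\label{lem:A}
There are arbitrarily large $A$ with the following property. Let $\Psi$ be an even unit solution of $i\dot\Psi=T_1[\Psi]\Psi$ on $\R$. Suppose that $\|L\Psi\|^2\le2$, that $a(\Psi(s))=O(e^{\gamma s/2})$ as $s\to-\infty$, and that $a(\Psi)\not\equiv0$. Then $\|L\Psi\|^2=2$ and
$$\int_\R e^{-\zeta s/A}Q(\Psi(s))\,ds\ne0.$$
\end{lemma}
\begin{proof}
The quantity $\|L\Psi\|$ is conserved, by Lemma \ref{lem:pair}. Letting $s\to-\infty$, we see that $\|L\Psi\|^2=2$.

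Write \eqref{eq:w} as $\dot w=\mathcal Mw+R(w)$, where $R$ is smooth and vanishes to second order. Integrating from $-\infty$ gives $|z'|+\|w'\|=O(e^{\gamma s})$, and integrating backwards from a fixed time gives $z=O(|s|e^{\gamma s})$. So $z_\infty=\lim_{s\to-\infty}e^{-\zeta s}z(s)$ exists, and
$$w(s)=w_{\rm lin}(s)+\int_{-\infty}^se^{(s-s')\mathcal M}R(w(s'))\,ds'=w_{\rm lin}(s)+O(e^{2\gamma s}).$$
Here $w_{\rm lin}$ has coordinates $(z,z',w')=(z_\infty e^{\zeta s},0,0)$. This integral equation is a contraction near $-\infty$ in the norm $\sup e^{-3\gamma s/4}\|w(s)\|$. Thus $z_\infty$ determines $\Psi$ up to a constant phase, and $z_\infty\ne0$.

Time translations and the rotations $e^{-i\theta\N}$ act transitively on the nonzero values of $z_\infty$. They multiply the integral in the lemma by a nonzero number. It therefore suffices to consider a single $\Psi$. By \eqref{eq:moment}, $Q(\Psi)$ is bounded, and as $s\to-\infty$
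$$Q(\Psi)=\sqrt{12}\,w_4+\sqrt2\,\ol{w_0}+O(a^2)=\frac{\sqrt{12}+\sqrt2\,\xi}{1-\xi^2}\,z_\infty e^{\zeta s}+O(e^{2\gamma s}).$$
The coefficient is nonzero because $\xi\notin\R$. Hence $\sigma\mapsto\int e^{-\sigma\zeta s}Q(\Psi(s))\,ds$ is analytic on $(0,1)$ and unbounded as $\sigma\to1$. Its zeros are isolated, and we choose $\sigma=1/A$ to avoid them.
\end{proof}

\subsection{Flat model: transfer of the instability}
Let $c_1>0$ be a small absolute constant, to be fixed below.

\begin{defn}[Departure]
A function $\psi(\tau)$ \emph{departs} if there is $\tau_*\in[\frac1{2\gamma}\log K,\frac2\gamma\log K]$ such that
$$b(\psi(\tau_*))\ge c_1,\qquad a(\psi(\tau))\le e^{-\gamma(\tau_*-\tau)/2}+K^{-\frac12}\quad\text{for }0\le\tau\le\tau_*.$$
It departs \emph{strictly} if both inequalities are strict. If $\psi$ is not normalised, $a$ and $b$ are evaluated at $\psi/\|\psi\|$.
\end{defn}

\begin{prop}[Transfer]\label{prop:transfer}
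Let $A$ be sufficiently large and as in Lemma \ref{lem:A}, and let $K$ be sufficiently large. Consider a chain of height $I$. If $I=0$, or if $I\ge1$ and $\tau\mapsto\psi_1(\tau/A)$ departs, then $\psi_0$ departs strictly.
\end{prop}
\begin{proof}
Fix $A$. It suffices to prove the conclusion along a subsequence of any sequence of such chains with $K\to\infty$. We work on $0\le\tau\le\frac2\gamma\log K$. Constants in $\les$ and $O(\cdot)$ may depend on $A$ but not on $K$, while constants denoted by $C$ are absolute. Write $a_i=a(\psi_i)$ and $a_-=\sup_{i<0}a_i$.

\smallskip\noindent\textbf{Step 1: the other beams.}
By Lemma \ref{lem:pair}, $\|V_i\|\le C$ and $\|[L,V_i]\|\le C\kappa$. All operators in \eqref{eq:chain} preserve the domain of $L$, and the self-interaction conserves $\|L\psi_i\|$. Hence
\begin{equation}\label{eq:L}
\big|\|L\psi_i(\tau)\|-\sqrt2\big|\le CA^i\kappa\tau.
\end{equation}
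In particular $\|\psi_i\|_1\les A^i$ for $i\ge0$.

Differentiating $|\la\psi_i,h_2\ra|^2$ gives $|\dot a_i|\le A^i\|\Pi^\perp(T_1[\psi_i]+V_i)h_2\|$. The operator $T_q[h_2]$ is diagonal, and $g\otimes\ol g-h_2\otimes h_2$ has trace norm $2a(g)$. So Lemma \ref{lem:pair} gives
$$\|\Pi^\perp T_q[g]h_2\|\le C\min(1,q^{\frac12})a(g),\qquad\|\Pi^\perp T_q[g]h_2\|\le Cq^{-\frac12}\|g\|_1\quad(q\ge1).$$
For $i<0$, apply the first bound to the beams of negative index, both bounds to $\psi_0$, and the second to the beams of positive index. We obtain
$$a_-(\tau)\le\frac CA\int_0^\tau\Big(a_-+O\big(K^{-\frac12}\min(a_0,K^{-\frac12})+K^{-2}\big)\Big).$$
If $A$ is large, then $e^{C\tau/A}\le K^{1/50}$, and therefore
\begin{equation}\label{eq:lower}
a_-(\tau)\les K^{\frac1{40}}\Big(K^{-\frac12}\min\big(\sup_{[0,\tau]}a_0,K^{-\frac12}\big)+K^{-2}\Big).
\end{equation}

\smallskip\noindent\textbf{Step 2: the equation for $\psi_0$.}
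Let $n\in\{0,2,4\}$, and consider the part of $V_0h_n$ orthogonal to $h_n$. By \eqref{eq:upper}, the beam $d=1$ contributes $O(K^{-1})$ to it, and the beams $d\ge2$ contribute $O(K^{-2})$. For $d<0$ we apply Lemma \ref{lem:comm} to $T_q[\psi_d]-T_q[h_2]$ with $q=K^d$, whose commutator with $L$ is $O(qa_d)$. These beams contribute $O(K^{-1/2}a_-)$ in total. Applying the same lemma to $V_0$, we see that the three numbers $\la V_0h_n,h_n\ra$ differ by $O(K^{-1/2})$.

Let $z,z',w'$ be the coordinates of $\psi_0$. While $a_0\le1/2$, \eqref{eq:w} gives
\begin{gather}
\dot z=\zeta z+F+e,\qquad\dot z'=(-\gamma-i\omega)z'+F'+e',\qquad\tfrac d{d\tau}\|w'\|\le Ca_0^2+O(K^{-1}),\label{eq:z}\\
|e|+|e'|\le Ca_0^2+O\big(K^{-\frac12}(|z|+|z'|+a_-)+K^{-2}\big).\notag
\end{gather}
In the third relation we used that $V_0$ is self-adjoint. The forcing by the next beam is
$$F=-2i\kappa\Big(\la T_K[\psi_1]h_2,h_4\ra+\xi\,\ol{\la T_K[\psi_1]h_2,h_0\ra}\Big),$$
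and $F'$ is the same expression with $\ol\xi$ in place of $\xi$. Both vanish if $I=0$.

Put $G_n=h_2h_n$. These functions are even, and $\int h_mh_{m+2}=0$. So Taylor's formula gives
\begin{gather*}
K\Big|\int G_n(K^{-\frac12}y)h_mh_{m+2}\,dy\Big|\les1+m,\\
K\int G_n(K^{-\frac12}y)h_mh_{m+2}\,dy\to\tfrac14G_n''(0)\sqrt{(m+1)(m+2)}.
\end{gather*}
By \eqref{eq:T}, \eqref{eq:moment} and \eqref{eq:L},
\begin{equation}\label{eq:F}
K^{\frac32}(|F|+|F'|)\les a_1+K^{-\frac12}\log K.
\end{equation}
Moreover, if $\psi_1\to g$ in the norm $\|\cdot\|_1$ up to phases, then
\begin{equation}\label{eq:Flimit}
K^{\frac32}F\to-\tfrac{iA}2\big(G_4''(0)+\xi G_0''(0)\big)Q(g).
\end{equation}
The constant is nonzero, since $G_n''(0)=-(2n+6)h_2(0)h_n(0)$ is real and nonzero, and $\xi\notin\R$.

\smallskip\noindent\textbf{Step 3: the push does not cancel.}
Suppose $I\ge1$. Let $\tau_1=\tau_*/A$, where $\tau_*$ is the departure time of $\psi_1(\cdot/A)$. Then $\tau_1\to\infty$ and $e^{\gamma\tau_1}\le K^{0.1}$.

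By Lemma \ref{lem:comm}, $V_1$ is a real scalar plus a bounded operator that tends strongly to zero, uniformly in time. Remove the scalar by a phase. By \eqref{eq:L} and the Arzel\`a--Ascoli theorem, a subsequence of $\psi_1(\tau_1+s/A)$ converges locally uniformly in $L^2$. The limit $\Psi(s)$ satisfies the hypotheses of Lemma \ref{lem:A}, because $a(\Psi(s))\le e^{\gamma s/2}$ for $s\le0$ and $b(\Psi(0))\ge c_1$. Since $\|L\psi_1\|^2\to2=\|L\Psi\|^2$, the convergence also holds in $\|\cdot\|_1$. Define
$$Z(\tau)=\int_0^\tau e^{-\zeta(s-\tau_1)}K^{\frac32}F(s)\,ds.$$
By \eqref{eq:F}, the integrand is $O(e^{-\gamma|s-\tau_1|})$, up to a term whose integral is $O(K^{-0.4}\log K)$. So $Z=O(1)$. By \eqref{eq:Flimit}, dominated convergence and Lemma \ref{lem:A}, $Z(\tau)$ converges to a nonzero constant, uniformly for $\tau\ge\tau_1+\frac1{2\gamma}\log K$.

\smallskip\noindent\textbf{Step 4: small amplitudes.}
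Still let $I\ge1$, so that $\psi_0(0)=h_2$. Let $[0,\tau']$ be the largest interval on which $|z|\le K^{-0.9}$ and $a_0\le K^{-0.85}$. On it $a_-\les K^{-1.3}$ by \eqref{eq:lower}. Then \eqref{eq:z} and \eqref{eq:F} give
$$|z'|\les K^{-1.4},\qquad\|w'\|\les K^{-1}\log K,\qquad|e|\les K^{-1.7}+K^{-\frac12}|z|.$$
In particular the constraint on $a_0$ is never attained. Integrate the equation for $z$, using $K^{-0.2}e^{\gamma\tau_1}\to0$ and $K^{-1/2}\log K\to0$. This gives
$$K^{\frac32}e^{-\zeta(\tau-\tau_1)}z(\tau)=Z(\tau)+o(1)\quad\text{on }[0,\tau'].$$
By Step 3, $\tau'=\tau_1+0.6\gamma^{-1}\log K+O(1)$, and at this time
\begin{equation}\label{eq:cone}
|z|=K^{-0.9},\qquad|z'|+\|w'\|\le\tfrac12|z|.
\end{equation}
If $I=0$, then \eqref{eq:cone} holds at $\tau'=0$ by the choice of $g^*$.

\smallskip\noindent\textbf{Step 5: growth.}
Let $\ve_0$ be a small absolute constant. Continue from $\tau'$ as long as $a_0\le\ve_0$, $|z|\ge K^{-0.9}$ and $|z'|+\|w'\|\le|z|$. In this region $a_0$, $b(\psi_0)$ and $|z|$ are comparable, with absolute constants. By \eqref{eq:lower} and \eqref{eq:F}, all forcing and error terms in \eqref{eq:z} are at most $(C\ve_0+o(1))|z|$. Hence
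$$\tfrac34\gamma|z|\le\tfrac d{d\tau}|z|\le\tfrac54\gamma|z|,\qquad\tfrac d{d\tau}\big(|z'|+\|w'\|\big)\le\tfrac14\gamma|z|.$$
So the region can only be left at a time $\tau_0$ with $a_0(\tau_0)=\ve_0$. Moreover
$$0.72\log K-O(1)\le\gamma(\tau_0-\tau')\le1.2\log K+O(1).$$
As $\gamma\tau'\le0.7\log K+O(1)$, the time $\tau_0$ lies in the required interval. We have $a_0\le K^{-0.85}$ on $[0,\tau']$ and $a_0\le C\ve_0e^{-3\gamma(\tau_0-\tau)/4}$ on $[\tau',\tau_0]$. Also $b(\psi_0(\tau_0))\ge\ve_0/C$. We take $C\ve_0<1$ and $c_1=\ve_0/(2C)$, and conclude that $\psi_0$ departs strictly.
\end{proof}

\subsection{Spherical harmonics: proof of Theorem \ref{thm:main}}\label{sec:end}
Choose $\eta$ so small that $\max(s,1/8)<1/4-C\eta$, for the constants $C$ in \eqref{eq:apriori} and \eqref{eq:L4} below. Choose $A$, and then $K$, as in Proposition \ref{prop:transfer}, with $K^\eta\ge A$. Finally choose $j_0$ so large that Section \ref{sec:red} applies and
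$$f=\sum_{j\ge j_0}m_j^{1/2}e_{N_j,2}$$
satisfies $\|f\|_{H^s}<\ve$. Then $f_J\to f$ in $H^s$. If $\mu=-1$, we replace $g^*$ by its complex conjugate in \eqref{eq:data}. The conjugates of the limits in Proposition \ref{prop:limit} then form a chain, and $a$ and $b$ are unchanged by conjugation.

\emph{We claim that there is $j_1$ such that $\phi^J_j$ departs whenever $J\ge j\ge j_1$.} Suppose not. Taking the largest failing $j$ for a given $J$, we find $j_\nu\to\infty$ and $J_\nu\ge j_\nu$ such that $\phi^{J_\nu}_{j_\nu}$ does not depart, while either $J_\nu=j_\nu$ or $\phi^{J_\nu}_{j_\nu+1}$ departs. Pass to the chain of Proposition \ref{prop:limit}. Departure is preserved under uniform limits, so this chain satisfies the hypothesis of Proposition \ref{prop:transfer}. Hence $\psi_0$ departs strictly. But then $\phi^{J_\nu}_{j_\nu}$ departs for large $\nu$, which is a contradiction.

By \eqref{eq:apriori}, each $P_Mu^J$ is bounded in $C^\alpha([0,1];L^2)$. By \eqref{eq:dual} and \eqref{eq:triY}, we also have
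\begin{equation}\label{eq:L4}
\|P_Mu^J\|_{L^4([0,1]\times\s^2)}\les M^{\frac18-\frac14+C\eta}.
\end{equation}
So a subsequence of $u^J$ converges in $C([0,1];H^s)\cap L^4([0,1]\times\s^2)$. The limit $u$ solves \eqref{eq:NLS} with datum $f$. By the claim, for every large $j$ there is $t_j\le2\log K/(\gamma A^j)$ such that
\begin{equation}\label{eq:broken}
|\la u(t_j),e_{N_j,0}\ra|^2+|\la u(t_j),e_{N_j,4}\ra|^2\ge\tfrac12c_1^2m_j.
\end{equation}

Let $\tilde u$ be obtained from $u$ by a quarter turn about the vertical axis. It is the limit of the rotated smooth solutions. Since $N_j\equiv2\pmod4$, this rotation fixes $e_{N_j,2}$ and changes the signs of $e_{N_j,0}$ and $e_{N_j,4}$. Thus $\tilde u(0)=f$, while $\tilde u(t_j)\ne u(t_j)$ by \eqref{eq:broken}. As $t_j\to0$, the theorem follows.\qed

\section{Appendix: Gaussian beams and Hermite functions}\label{sec:app}

\subsection{Beams}\label{sec:beams}
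Let $x$ be the vertical coordinate and $\theta$ the longitude. For $n\le k$, the function $e_{k,n}$ is a positive multiple of
$$e^{i(k-n)\theta}(1-x^2)^{\frac{k-n}2}C_n^{(k-n+1/2)}(x),$$
where $C_n^{(\cdot)}$ is the Gegenbauer polynomial. Fix $n$, put $x=k^{-1/2}y$, and let $k\to\infty$. Then $k^{-1/4}e^{-i(k-n)\theta}e_{k,n}$ converges to $\sqrt2\,h_n(y)$, and it is dominated by a constant times $\la y\ra^ne^{-y^2/4}$. Therefore, if $k'/k\to q$ and $n_1+n_3=n_2+n_4$,
\begin{equation}\label{eq:coeff}
k^{-\frac12}\int e_{k,n_1}\ol{e_{k,n_2}}\,e_{k',n_3}\ol{e_{k',n_4}}\to2\int(h_{n_1}h_{n_2})(q^{-\frac12}y)\,(h_{n_3}h_{n_4})(y)\,dy.
\end{equation}
The integral on the left vanishes if $n_1+n_3\ne n_2+n_4$.

The raising operator $L_+$ of angular momentum is a complex vector field that commutes with $\Delta$. It satisfies
$$L_+e_{k,n}=\pm\sqrt{n(2k-n+1)}\,e_{k,n-1},\qquad[L_+,\pi_kV\pi_k]=\pi_k(L_+V)\pi_k.$$
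The following lemma applies both to $(2k)^{-1/2}L_+$ on $E_k$ and to $L$ on $L^2(\R)$.

\begin{lemma}\label{lem:comm}
Let $(e_n)_{n\ge0}$ be an orthonormal basis, finite or infinite. Suppose that $Se_0=0$ and $Se_n=s_ne_{n-1}$ with $1\le|s_n|\le\sqrt n$. Let $T$ be bounded and self-adjoint with $\|[S,T]\|\le\ve$, and put $t=\la Te_0,e_0\ra$. Then $\|(T-t)e_n\|\le C_n\ve$.
\end{lemma}
\begin{proof}
We may assume $t=0$. Every $g$ satisfies $\|g\|\le|\la g,e_0\ra|+\|Sg\|$. Taking $g=Te_0$ gives $\|Te_0\|\le\ve$. Taking $g=Te_n$ gives $\|Te_n\|\le\|Te_0\|+\sqrt n\|Te_{n-1}\|+\ve$.
\end{proof}

\subsection{The interaction of two beams}
The operator $T_q[g]$ is linear in $\varrho=g\otimes\ol g$, and we extend it to self-adjoint trace class $\varrho$. Put $\Phi(n)=h_n(0)^2$, so that $\Phi(n)\les\la n\ra^{-1/2}$.

\begin{lemma}\label{lem:pair}
We have $\|T_q[\varrho]\|\le C\min(1,q^{1/2})\|\varrho\|_{\rm tr}$ and $\|[L,T_q[\varrho]]\|\le C\min(1,q)\|\varrho\|_{\rm tr}$. For unit vectors $g$ in the domain of $L$, we have $\im\la LT_1[g]g,Lg\ra=0$ and
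\begin{equation}\label{eq:upper}
\|T_q[g]h_n-\Phi(n)h_n\|\le C_nq^{-\frac12}\|g\|_1\quad\text{for }q\ge1.
\end{equation}
\end{lemma}
\begin{proof}
We work on $L^2(\R_y\times\R_{y'})$, and a prime denotes operators in $y'$. By \eqref{eq:T}, $\la T_q[g]f,\tilde f\ra=\la\mathcal B(f\otimes g),\tilde f\otimes g\ra$. Here $\mathcal B$ is the average of $\sqrt q\,\delta(\sqrt q\,y-y')$ under the periodic flow of $\N+\N'$. Put
$$\tan\vartheta=q^{-\frac12},\qquad L_1=L\cos\vartheta-L'\sin\vartheta,\qquad L_2=L\sin\vartheta+L'\cos\vartheta.$$
Rotating the coordinates by $\vartheta$, we find
$$\mathcal B=\cos\vartheta\;\Phi(L_1^*L_1),\qquad[L,\mathcal B]=\cos^2\vartheta\,[L_1,\Phi(L_1^*L_1)].$$
The last commutator has norm $\sup_n\sqrt n\,|\Phi(n)-\Phi(n-1)|<\infty$. Since $\cos\vartheta\le\min(1,q^{1/2})$, the two operator bounds follow. For $q=1$, $\mathcal B$ commutes with $\N+\N'$ and with the exchange of $y$ and $y'$. This gives $\im\la LT_1[g]g,Lg\ra=0$.

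Finally, the derivative of $\Phi(L_1^*L_1)$ in $\vartheta$ is, up to sign, its commutator with $L_1^*L_2-L_2^*L_1$. On the eigenspace $\N+\N'=m$ this has norm $O(\sqrt m)$. Integrating from $0$ to $\vartheta\le q^{-1/2}$ gives \eqref{eq:upper}.
\end{proof}

\subsection{Four integrals}\label{sec:integrals}
With $t=4y^2$, the Hermite polynomials of degrees $2$ and $4$ are $t-2$ and $t^2-12t+12$. Relative to $h_0$, their normalising factors are $\sqrt8$ and $\sqrt{384}$. The mean of $t^n$ for the probability density $\sqrt{2\pi}\,h_0^4$ is $(2n-1)!!$. Hence, in units of $(2\pi)^{-1/2}$,
$$\int h_2^4=\frac{41}{64},\qquad\int h_0^2h_2^2=\frac38,\qquad\int h_2^2h_4^2=\frac{329}{1024},\qquad\int h_0h_2^2h_4=\frac9{8\sqrt{384}}.$$
In the same units, $\beta=\frac38+\frac{329}{1024}-\frac{41}{64}=\frac{57}{1024}$ and $c=\frac{\sqrt{3456}}{1024}$. Since $3456>3249=57^2$, we have $c>\beta>0$.

\end{document}
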